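\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{{\rm e}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\BigO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
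\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\numberwithin{equation}{section}

\title[Completeness for accretive potentials]{Completeness and incompleteness of eigensystems of Schr\"odinger operators with accretive potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The root functions of a Schr\"odinger operator on the line with an accretive potential growing like $|x|^\gamma$ are known to be complete if $\gamma>2$, while for $\gamma=1$ the complex Airy operator has no eigenvalues. We prove that the critical exponent lies strictly between $1$ and $2$. The upper bound follows from a universal limit on the decay of semigroup orbits, valid for every locally integrable accretive potential. For the lower bound we construct real analytic potentials of superlinear growth with real spectrum and an eigensystem of infinite defect. Such potentials are exceptional: for all $\gamma>1$, under a sign condition at infinity, a potential with incomplete eigensystem is determined by its restriction to any half line. In the plane, we prove completeness for all accretive potentials on sets of finite area and for potentials of Gaussian growth.
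\end{abstract}

\maketitle

\section{Introduction}

A Schr\"odinger operator
\begin{equation}
T=-\Delta+V, \qquad V\in L^1_\loc(\Omega), \qquad \Re V\ge0,
\end{equation}
on an open set $\Omega\subset\R^d$ has an m-accretive Dirichlet realisation in $L^2(\Omega)$, see \cite{BK,Kato}. When its resolvent is compact, the first question about eigenfunction expansions is whether the eigensystem is \emph{complete}, i.e.~whether the root functions span a dense subspace.

The general results on this question rest on the theorem of Keldysh and Lidskii, see \cite[Cor.~XI.9.31]{DS}. It gives completeness if the numerical range lies in a sector of opening $\theta$ and the resolvent belongs to a Schatten class $\cS_p$ with $p\theta<\pi$. For potentials satisfying
\begin{equation}\label{growth}
|V(x)|+1\gs\langle x\rangle^\gamma
\end{equation}
and a mild condition on the sign changes of $\Im V$, any $p>d(\gamma+2)/(2\gamma)$ is admissible. Accretivity only provides $\theta=\pi$, so one arrives at the restrictions
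\begin{equation}\label{classical}
d=1, \qquad \gamma>2.
\end{equation}
This range goes back to Lidskii \cite{Lidskii}. It contains the imaginary cubic oscillator \cite{SK}, and it reappears for wider classes of potentials in \cite{AH,BST} and, in weighted spaces, in the recent work of Gerhat and Siegl \cite[Prop.~4.1]{GS}. In the opposite direction, the complex Airy operator $-\partial_x^2+\ii x$ in $L^2(\R)$ has compact resolvent and empty spectrum, see e.g.~\cite{Helffer}.

The gap $1<\gamma\le2$ cannot be entered by using only accretivity and the Schatten class. Indeed, $\partial_x$ in $L^2(0,1)$ with a Dirichlet condition at $0$ is m-accretive, its resolvent lies in $\cS_p$ for all $p>1$ and its spectrum is empty. The closest results beyond the Keldysh--Lidskii condition that we know of are due to Savchuk and Shkalikov \cite{SS} and Tumanov \cite{Tum1,Tum2}. They concern the potentials $cx^\alpha$ on the half line and use the asymptotics of solutions of these particular equations.

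One might expect either that \eqref{classical} is optimal or that superlinear growth always suffices. We show that both expectations are false, and we describe what is true instead.
\begin{enumerate}[\upshape (a)]
\item There is an absolute constant $p_0>1$ such that, for $d=1$ and \emph{every} accretive potential, the eigensystem is complete if the resolvent lies in $\cS_p$ with $p<p_0$, see Theorem~\ref{thm:line}. This covers \eqref{growth} for $\gamma=2$ and for a range of smaller exponents.
\item There are real analytic potentials of superlinear growth whose eigensystem is incomplete, see Theorem~\ref{thm:incomplete}.
\item Let $\gamma>1$ be arbitrary and let $\Im V$ be uniformly positive near $+\infty$ and uniformly negative near $-\infty$. Among all such potentials that agree on a given half line, at most one has an incomplete eigensystem, see Theorem~\ref{thm:unique}. By (b), this exception does occur.
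\item The restriction $d=1$ is not necessary either. For $d=2$, completeness holds for every accretive potential if $|\Omega|<\infty$, and also under a growth condition on $V$, see Theorem~\ref{thm:plane}.
\end{enumerate}
We do not determine the exact value of the critical exponent, and the question remains open for polynomial growth in the plane.

The proofs of (a) and (d) start from the fact that incompleteness produces a subharmonic function which vanishes in a half plane. If such a function grows almost linearly, then most of its Riesz mass is close to the boundary line. We exclude this by combining heat kernel domination with Plancherel's theorem and Carleman's determinant inequality. For (a), the argument is localised by conjugating $T$ with exponential weights, as in \cite{CT,GS}. Statement (c) is an argument of Denjoy--Carleman--Ahlfors type. The potentials in (b) are obtained by prescribing a Stokes multiplier in the sense of Sibuya \cite{Sibuya} and solving a Riemann--Hilbert problem by the method of Deift and Zhou \cite{DZ}. A related dressing of the Airy problem by finite products was used for a different purpose in \cite{BC}.

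Section~\ref{sec:results} contains the statements and Section~\ref{sec:proofs} the proofs. In Section~\ref{sec:appl} we treat power potentials and perturbations of the Airy operator. The results that we quote are listed in Appendix~\ref{app}.

\subsection{Notation}
We write $\langle x\rangle:=(1+|x|^2)^{1/2}$ and denote by $|E|$ the Lebesgue measure of $E$. The $L^2$ norm and the operator norm are $\|\cdot\|$, the Hilbert--Schmidt norm is $\|\cdot\|_{\cS_2}$. Functions on $\Omega$ are extended by zero. The relation $a\ls b$ means $a\le Cb$ with $C$ independent of the relevant variables, and $a\approx b$ means $a\ls b\ls a$. For $X,Y\in\C^2$ we set $X\wedge Y:=X_1Y_2-X_2Y_1$. Finally, $\sigma_3:=\operatorname{diag}(1,-1)$, and powers and logarithms are principal.

\section{Main results}\label{sec:results}

Throughout, $V\in L^1_\loc(\Omega)$ satisfies $\Re V\ge0$ and $T$ is the realisation from Theorem~\ref{thm:BK}. Let $\cN(T)$ be the space of all $f\in L^2(\Omega)$ for which
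\begin{equation}
u_f(\la):=(T-\la)^{-1}f, \qquad \Re\la<0,
\end{equation}
extends to an entire function with values in $L^2(\Omega)$. The identity $u_f=(T+1)^{-1}(f+(\la+1)u_f)$ extends as well, so $u_f(\la)\in\Dom(T)$ and $(T-\la)u_f(\la)=f$ for all $\la\in\C$.

If $T$ has compact resolvent, then $\cN(T)$ is the intersection of the kernels of all Riesz projections. As $T^*$ is the complex conjugate of $T$, it consists of those $f$ with $\int f\psi\,\dd x=0$ for all root functions $\psi$. Hence
\begin{equation}\label{N.compl}
\text{the eigensystem of $T$ is complete} \iff \cN(T)=\{0\}.
\end{equation}

\subsection{Completeness on the line}

The first theorem requires neither regularity nor growth of the potential.

\begin{theorem}[Arbitrary accretive potentials in one dimension]\label{thm:line}
There exists an absolute constant $p_0>1$ such that the following holds for every open $\Omega\subset\R$ and every $V\in L^1_\loc(\Omega)$ with $\Re V\ge0$.
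\begin{enumerate}[\upshape (i)]
\item If $0\ne f\in\cN(T)$, then
\[
\liminf_{r\to\infty}\,r^{-p_0}\log\max_{|\la|\le r}\|u_f(\la)\|>0.
\]
\item If $\|\e^{-tT}f\|\ls\exp(-t^\tau)$ for $t\ge0$ with some $\tau>p_0/(p_0-1)$, then $f=0$. In particular, $\e^{-tT}$ is injective.
\item If $(T+1)^{-1}\in\cS_p$ for some $p<p_0$, then the eigensystem of $T$ is complete.
\end{enumerate}
\end{theorem}

\subsection{Incomplete eigensystems}

\begin{theorem}[Superlinear growth does not suffice]\label{thm:incomplete}
There exists $\gamma_1\in(1,2)$ such that for every $\gamma\in(1,\gamma_1)$ there is a real analytic $V:\R\to\C$ with $\Re V\ge1$, $|V'(x)|\ls\langle x\rangle^{\gamma-1}$ and
\begin{equation}\label{V.asym}
V(x)=\e^{\pm\ii\frac\pi2(2-\gamma)}|x|^\gamma(1+o(1)), \qquad x\to\pm\infty,
\end{equation}
for which the closed span of the root functions of $T$ has infinite codimension in $L^2(\R)$. Moreover, with some $c_1\in\R$ and $c_2>0$,
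\[
\sigma(T)=\big\{c_1+c_2\,n^{\frac{2\gamma}{\gamma+2}}\,:\,n\in\N\big\}.
\]
\end{theorem}

The potentials in \cite[Prop.~4.1]{GS} are the accretive $V\in L^2_\loc(\R)$ which satisfy \eqref{growth} and admit a multiplier, see Theorem~\ref{thm:GS}. Let $\gamma_*$ be the infimum of the exponents $\gamma$ for which all these potentials have a complete eigensystem in $L^2(\R)$. Their resolvents lie in $\cS_p$ for $p>1/2+1/\gamma$, and the potentials in Theorem~\ref{thm:incomplete} admit a multiplier. Thus we obtain the following.

\begin{corollary}[Critical exponent]
We have $\gamma_1\le\gamma_*\le2/(2p_0-1)$, and so
\[
1<\gamma_*<2.
\]
\end{corollary}

\begin{remark}
The functions $f\in\cN(T)$ constructed for Theorem~\ref{thm:incomplete} satisfy $|f(x)|\ls\exp(-c|x|^{1+\gamma/2})$ with $c>0$. By the invariance of root functions in \cite[Thm.~2.11]{GS}, the eigensystem therefore remains incomplete in all spaces with the weights $\exp(\pm\langle x\rangle^\alpha)$, $0<\alpha<1+\gamma/2$, considered in \cite[Sec.~4.1]{GS}.
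\end{remark}

\subsection{Uniqueness of exceptional potentials}

\begin{assumption}\label{asm:sign}
Let $V\in L^1_\loc(\R)$ with $\Re V\ge0$ and assume that there are $x_0,c_0>0$ such that
\[
\Im V(x)\ge c_0 \quad\text{for } x\ge x_0, \qquad \Im V(x)\le-c_0 \quad\text{for } x\le-x_0.
\]
\end{assumption}

The reverse choice of signs reduces to this one by complex conjugation. If the signs at both ends agree, then the Keldysh--Lidskii theorem applies with any $\theta>\pi/2$.

\begin{theorem}[At most one exception]\label{thm:unique}
Let $V_1$ and $V_2$ satisfy Assumption~{\rm\ref{asm:sign}} and let the resolvents of the corresponding operators lie in $\cS_p$ for some $p<3/2$. Suppose that $V_1=V_2$ on a half line and that both eigensystems are incomplete. Then $V_1=V_2$ a.e.~in $\R$.
\end{theorem}

By Theorem~\ref{thm:GS}, the Schatten class condition holds for potentials in $L^2_\loc(\R)$ satisfying Assumption~\ref{asm:sign} and \eqref{growth} with $\gamma>1$. In particular, every non-zero bounded perturbation with compact support restores completeness in Theorem~\ref{thm:incomplete}.

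\subsection{Completeness in the plane}

\begin{theorem}[Two dimensions]\label{thm:plane}
Let $\Omega\subset\R^2$ be open and let $V\in L^1_\loc(\Omega)$ with $\Re V\ge0$. Assume that one of the following holds.
\begin{enumerate}[\upshape (i)]
\item $|\Omega|<\infty$.
\item $\||V|^\frac12u\|\ls\|Tu\|+\|u\|$ for $u\in\Dom(T)$, and $\nu(r):=|\{x\in\Omega:|V(x)|<r\}|$ satisfies
\begin{equation}\label{nu}
\int_1^\infty\frac{\dd r}{r(1+\nu(r))}=\infty.
\end{equation}
\end{enumerate}
Then $T$ has compact resolvent and its eigensystem is complete.
\end{theorem}

The inequality in (ii) holds whenever $V$ admits a multiplier, and \eqref{nu} holds if $|V(x)|+1\gs\exp(c|x|^2)$ with some $c>0$.

\section{Proofs and lemmas}\label{sec:proofs}

In Sections~\ref{ssec:sub}--\ref{ssec:compl}, the letters $c$ and $C$ denote positive \emph{absolute} constants.

\subsection{Subharmonic functions vanishing in a half plane}\label{ssec:sub}

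\begin{lemma}[Growth lemma]\label{lem:sub}
Let $v:\C\to[0,\infty)$ be continuous and subharmonic with $v(\la)=0$ for $\Re\la\le1$. Then
\[
a_v(r):=\frac1r\int_{-\pi/2}^{\pi/2}v(r\e^{\ii\varphi})\cos\varphi\,\dd\varphi
\]
is non-decreasing and
\begin{equation}\label{half.disc}
v(\la)\le Ca_v(r)(\Re\la)_+, \qquad |\la|\le r/2.
\end{equation}
Suppose in addition that, with $r_0\ge1$ and a non-decreasing function $\Lambda>0$,
\begin{equation}\label{line.int}
\int_{-2r}^{2r}v(s+\ii\eta)\,\dd\eta\le\Lambda(r)s^2, \qquad r\ge r_0, \quad 1\le s\le2r.
\end{equation}
Then, for all $r\ge r_0$ with $a_v(r)>0$,
\begin{equation}\label{sub.concl}
\int_r^\infty\frac{\dd t}{t\Lambda(t)}\le\frac{C}{a_v(r)}.
\end{equation}
\end{lemma}

\begin{proof}
The Poisson kernel of the right half disc of radius $r$ is the odd reflection of the kernel of the disc. On the arc, it is bounded by $Cr^{-1}\Re\la\cos\varphi$ if $|\la|\le r/2$, which gives \eqref{half.disc}. Let $\mu:=\Delta v/(2\pi)$ and $n(r):=\mu(\{|\la|\le r\})$. Green's formula for $v$ and the harmonic function $\Re\la$ shows that $a_v$ is locally absolutely continuous with
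\begin{equation}\label{a.der}
a_v'(r)=\frac{2\pi}{r^3}\int_{|\la|\le r}\Re\la\,\dd\mu(\la)\ge0.
\end{equation}
By Jensen's formula for the radii $r/k$ and $r$ with $k\ge2$, and by \eqref{half.disc},
\[
\frac{ra_v(r)}{2\pi}\le\frac1{2\pi}\int_{-\pi}^\pi v(r\e^{\ii\varphi})\,\dd\varphi\le\frac Ck\,ra_v(r)+n(r)\log k.
\]
Fixing $k$ large, we obtain
\begin{equation}\label{n.lower}
n(r)\ge c\,ra_v(r).
\end{equation}

Assume now \eqref{line.int} and let $r\ge r_0$. Fix $0\le\chi\in C_0^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For $0<s\le r$, the Laplacian of $\chi(\Re\la/s)\chi(\Im\la/r)$ is bounded by $Cs^{-2}$. Testing $\mu$ with this function gives
\[
\mu(\{|\la|\le r,\ \Re\la\le s\})\le\frac{C}{s^2}\int_0^{2s}\Lambda(r)\sigma^2\,\dd\sigma=C_1s\Lambda(r).
\]
The bound remains true for $s>r$, as the left side does not change. For $s=n(r)/(2C_1\Lambda(r))$, at least half of the mass $n(r)$ thus lies in $\Re\la>s$. From \eqref{a.der} and \eqref{n.lower} we get
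\[
a_v'(r)\ge c\,\frac{n(r)^2}{r^3\Lambda(r)}\ge c\,\frac{a_v(r)^2}{r\Lambda(r)}.
\]
Dividing by $a_v^2$ and integrating yields \eqref{sub.concl}.
\end{proof}

\subsection{Estimates on vertical lines}

\begin{lemma}[Local determinant bound]\label{lem:det}
Let $s>0$ and let $B$, $K$ be operators in a Hilbert space with $\|B\|\le1/(8s)$ and $K\in\cS_2$. Let $y$ be a vector valued function, holomorphic near $|\zeta|\le4s$, such that
\[
\|y(\zeta)-\zeta(B+K)y(\zeta)\|\le\tfrac14, \qquad |\zeta|\le4s.
\]
Then $\log\|y(2s)\|\le96s^2\|K\|_{\cS_2}^2$.
\end{lemma}

\begin{proof}
Set $K_\zeta:=\zeta(1-\zeta B)^{-1}K$ and $k:=8s\|K\|_{\cS_2}$. Then $\|K_\zeta\|_{\cS_2}\le k$ and $\|(1-K_\zeta)y(\zeta)\|\le1/2$. The function $\Theta(\zeta):=\det_2(1-K_\zeta)$ is holomorphic with $\Theta(0)=1$. Since $\e^{1/2}<2$, Theorem~\ref{thm:Carleman} gives
\[
\log\|y(\zeta)\|\le\tfrac12k^2-\log|\Theta(\zeta)|, \qquad |\zeta|=4s.
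\]
The right side is non-negative, and its mean over the circle is at most $k^2/2$ by Jensen's inequality. The left side is subharmonic in the disc, and the Poisson kernel at $\zeta=2s$ is at most $3$. Hence $\log\|y(2s)\|\le3k^2/2$.
\end{proof}

The same argument, applied on large discs to $(1-(\la+1)(T+1)^{-1})u_f=(T+1)^{-1}f$ with the $\cS_p$ version of Theorem~\ref{thm:Carleman}, gives the classical bound
\begin{equation}\label{order}
\log^+\|u_f(\la)\|\ls1+|\la|^p \qquad\text{if } (T+1)^{-1}\in\cS_p,\ p\ge1,\ f\in\cN(T).
\end{equation}

\begin{lemma}[Averaged Hilbert--Schmidt bound]\label{lem:HS}
Let $d\le2$, $s>0$ and $|E|<\infty$. Let $\phi:\R^d\to\R$ be bounded and Lipschitz with $|\nabla\phi|\le\sqrt s/2$. Then
\[
R_\eta:=1_E\,\e^{-\phi}(T+s-\ii\eta)^{-1}\e^{\phi}, \qquad \eta\in\R,
\]
satisfies $\|R_\eta\|\le4/s$ and $R_\eta=B_\eta+K_\eta$, where
\[
\|B_\eta\|\le\frac1{16s}, \qquad \int_\R\|K_\eta\|_{\cS_2}^2\,\dd\eta\le C|E|\,s^{\frac d2-1}.
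\]
\end{lemma}

\begin{proof}
We have $R_\eta=\int_0^\infty\e^{\ii\eta t}S_t\,\dd t$ with $S_t:=\e^{-st}1_E\e^{-\phi}\e^{-tT}\e^\phi$. Let $g_t$ be the heat kernel of $\R^d$. Since $\sqrt s|x|/2\le|x|^2/(8t)+st/2$, Theorem~\ref{thm:BK} gives
\[
|S_tf|\le2\e^{-st/2}\,1_E\,(g_{2t}*|f|).
\]
Hence $\|S_t\|\le2\e^{-st/2}$ and $\|S_t\|_{\cS_2}^2\le C|E|\e^{-st}t^{-d/2}$. Let $B_\eta$ and $K_\eta$ be the parts of the integral over $t<1/(32s)$ and $t>1/(32s)$, respectively. The operator norm bounds are immediate, and the last bound follows from Plancherel's theorem for functions with values in $\cS_2$.
\end{proof}

\subsection{Completeness on the line and in the plane}\label{ssec:compl}

In both proofs below, adding a constant to $V$ does not affect the claims. Given $0\ne f\in\cN(T)$, we may thus assume that
\begin{equation}\label{normal}
\Re V\ge2, \qquad \|f\|\le\tfrac1{32}.
\end{equation}
Then $u:=u_f$ satisfies $\|u(\la)\|\le1$ for $\Re\la\le1$, and $u(\la)\to0$ as $\Re\la\to-\infty$.

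\begin{proof}[Proof of Theorem~{\rm\ref{thm:line}}]
(i) For $j\in\Z$, let $J_j:=(j,j+1)$ and
\[
v_j(\la):=\log^+\|u(\la)\|_{L^2(J_j)}, \qquad a(r):=\sup_{j\in\Z}a_{v_j}(r).
\]
The function $a$ is non-decreasing and
\begin{equation}\label{a.upper}
ra(r)\le2\log^+\max_{|\la|\le r}\|u(\la)\|.
\end{equation}
By Liouville's theorem, not all $v_j$ vanish identically. Hence $a(r)>0$ for large $r$ by \eqref{half.disc}.

We verify \eqref{line.int} for $v_j$. Fix $j$, $r\ge1$, $1\le s\le2r$ and $|\eta|\le2r$, and write $\la=-s+\ii\eta+\zeta$ with $|\zeta|\le4s$. Then $|\la|\le12r$ and $\Re\la\le3s$, so \eqref{half.disc} gives
\begin{equation}\label{H}
\|u(\la)\|_{L^2(J_k)}\le\e^H, \qquad k\in\Z, \qquad H:=Cs\,a(24r).
\end{equation}
For real $\theta\in C_0^\infty(\R)$, the inequality $\|(\theta u)'\|^2\le\Re\langle T\theta u,\theta u\rangle$ reads
\begin{equation}\label{Cacc}
\|(\theta u)'\|^2\le\Re\la\,\|\theta u\|^2+\Re\langle f,\theta^2u\rangle+\|\theta'u\|^2.
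\end{equation}
Thus also $\|u'(\la)\|_{L^2(J_k)}\le C\sqrt s\,\e^H$ for all $k$, where the prime denotes $\partial_x$.

With $\ell>0$ to be selected, let
\[
\phi(x):=\tfrac12\sqrt s\,\min\{\dist(x,J_j),\ell\}, \qquad E:=\{x:\dist(x,J_j)\le\ell+1\}.
\]
Let $0\le\chi\le1$ be smooth and supported in $E$, with $\chi=1$ where $\dist(x,J_j)\le\ell$ and $|\chi'|+|\chi''|\le C$. The function $y(\zeta):=\e^{-\phi}\chi u(\la)$ satisfies
\[
y-\zeta R_\eta y=R_\eta\,\e^{-\phi}(\chi f-2\chi'u'-\chi''u).
\]
As $\phi=\sqrt s\ell/2$ on the support of $\chi'$, the norm of the right side is at most
\[
4\|f\|+C\exp\big(H-\tfrac12\sqrt s\,\ell\big).
\]
This does not exceed $1/4$ if we take $\ell:=2(H+C)/\sqrt s$ with a large $C$. This choice is independent of $\eta$ and gives $|E|\le C(1+\sqrt s\,a(24r))$. Since $y(2s)=u(s+\ii\eta)$ on $J_j$, Lemmas~\ref{lem:det} and~\ref{lem:HS} yield
\[
\int_{-2r}^{2r}v_j(s+\ii\eta)\,\dd\eta\le Cs^\frac32|E|\le C\big(1+a(24r)\big)s^2.
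\]

We apply Lemma~\ref{lem:sub} to each $v_j$ and optimise in $j$. For large $r$, this gives
\begin{equation}\label{a.ineq}
\int_r^\infty\frac{\dd t}{t(1+a(24t))}\le\frac C{a(r)}.
\end{equation}
The convergence of the integral forces $a(r)\to\infty$. Set $I(r):=\int_r^\infty\dd t/(ta(t))$. By \eqref{a.ineq}, there is an absolute constant $C_0$ such that for almost all large $r$
\[
I(r)\le\frac{\log24}{a(r)}+I(24r)\le\frac{C_0}{a(r)}=-C_0\,rI'(r).
\]
Hence $r^{1/C_0}I(r)$ is bounded as $r\to\infty$. Since $1/a(\e r)\le I(r)$, we get $a(r)\gs r^{1/C_0}$. In view of \eqref{a.upper}, the claim holds with $p_0:=1+1/C_0$.

(ii) The function $u_f(\la)=\int_0^\infty\e^{\la t}\e^{-tT}f\,\dd t$ is entire of order at most $\tau/(\tau-1)<p_0$, so $f=0$ by (i).

(iii) This follows from (i), \eqref{order} and \eqref{N.compl}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:plane}}]
Let $E_r:=\Omega$ in case (i) and $E_r:=\{x\in\Omega:|V(x)|<r^3\}$ in case (ii). In both cases $|E_r|<\infty$ and
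\begin{equation}\label{Er}
\int_1^\infty\frac{\dd r}{r(1+|E_r|)}=\infty.
\end{equation}
For $1\le s\le2r$ and $|\eta|\le2r$, we have $\|T(T+s-\ii\eta)^{-1}\|\le Cr/s$. Thus
\begin{equation}\label{tail}
\|1_{\Omega\setminus E_r}(T+s-\ii\eta)^{-1}\|\ls r^{-\frac12}s^{-1}.
\end{equation}
The operator $1_{E_r}(T+1)^{-1}$ is dominated by $1_{E_r}(1-\Delta)^{-1}$, so it is Hilbert--Schmidt. By \eqref{tail}, the resolvent of $T$ is compact.

Suppose that $0\ne f\in\cN(T)$, assume \eqref{normal} and set $v:=\log^+\|u\|$. By Liouville's theorem, $v\not\equiv0$. Let $r$ be so large that the norm in \eqref{tail} is at most $1/(16s)$. Lemma~\ref{lem:HS} with $E=E_r$ and $\phi=0$ then gives $(T+s-\ii\eta)^{-1}=B+K_\eta$ with $\|B\|\le1/(8s)$. Lemma~\ref{lem:det} applies to $y(\zeta):=u(-s+\ii\eta+\zeta)$, because $y-\zeta(B+K_\eta)y=(T+s-\ii\eta)^{-1}f$. We obtain \eqref{line.int} with $\Lambda(r)=C(1+|E_r|)$, and \eqref{sub.concl} contradicts \eqref{Er}.
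\end{proof}

\subsection{Uniqueness of exceptional potentials}

In this section, Assumption~\ref{asm:sign} holds and constants may depend on $V$ and $f$. The Dirichlet realisation on $(x_0,\infty)$ has numerical range in $\{\Re\la\ge0,\ \Im\la\ge c_0\}$, so its resolvent set contains $\{\Im\la<c_0\}$. In this half plane there is therefore a holomorphic family of non-zero solutions $\psi_+(\cdot,\la)$ of $-\psi''+V\psi=\la\psi$ which lie in $H^1(x_0,\infty)$. Integration by parts gives
\begin{equation}\label{flux}
-\Im\big(\psi_+'\overline{\psi_+}\big)(x_0)=\int_{x_0}^\infty(\Im V-\Im\la)|\psi_+|^2\,\dd x>0.
\end{equation}
With $\Psi_+:=(\psi_+,\psi_+')$, it follows that $|\psi_+'-\ii\psi_+|\ge|\Psi_+|$ at $x_0$. We normalise by $(\psi_+'-\ii\psi_+)(x_0)=1$. The transfer matrix over a fixed bounded interval has norm at most $C\exp(C|\la|^{1/2})$. Hence, for any fixed base point $x_1\in\R$,
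\begin{equation}\label{Psi.bd}
|\Psi_+(x_1,\la)|\le C\exp\big(C|\la|^\frac12\big), \qquad \Im\la\le0.
\end{equation}
We define $\psi_-$ and $\Psi_-$ analogously at $-\infty$ for $\Im\la>-c_0$. For real $\la$ and $\eps>0$, we set
\[
e_\pm:=\frac{\Psi_\pm(x_1,\la)}{|\Psi_\pm(x_1,\la)|}, \qquad \delta(\la):=|e_+\wedge e_-|, \qquad \cE_\eps:=\{\la\ge1:\delta(\la)\ge\e^{-\eps\la}\}.
\]

\begin{proposition}[Angle between Weyl solutions]\label{prop:angle}
Let Assumption~{\rm\ref{asm:sign}} hold, let $(T+1)^{-1}\in\cS_p$ with $p\ge1$ and let the eigensystem of $T$ be incomplete. Then, for all sufficiently small $\eps>0$,
\[
\int_{\cE_\eps\cap[1,r]}\frac{\dd\la}\la\le(p-1)\log r+\BigO(1), \qquad r\to\infty.
\]
\end{proposition}

\begin{proof}
A shift of $\la$ does not affect the claim, so we assume $\Re V\ge1$. Let $0\ne f\in\cN(T)$, $u:=u_f$ and $U(\la):=(u(x_1,\la),u'(x_1,\la))$. The Cauchy data at $x_1$ are continuous in the graph norm of $T$. Thus $U$ is entire, $\log^+|U(\la)|\ls1+|\la|^p$ by \eqref{order}, and $|U(\la)|\le C_1\langle\la\rangle$ for $\Re\la\le0$.

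For real $\la\ge1$, \eqref{flux} and the transfer matrix bound give
\[
\|\psi_+\|_{L^2(x_1,\infty)}\le\e^{C\sqrt\la}\,|\Psi_+(x_1,\la)|.
\]
The Wronskian of $u$ and $\psi_+$ has derivative $f\psi_+$ and is integrable near $+\infty$. Hence $|U\wedge\Psi_+(x_1,\la)|=|\int_{x_1}^\infty f\psi_+\,\dd x|$. Arguing in the same way at $-\infty$, we get $|U\wedge e_\pm|\le\e^{C\sqrt\la}$. Since $(e_+\wedge e_-)U=(U\wedge e_-)e_+-(U\wedge e_+)e_-$, we conclude that
\begin{equation}\label{U.delta}
|U(\la)|\,\delta(\la)\le2\e^{C\sqrt\la}, \qquad \la\ge1.
\end{equation}

Define $v_\eps(\la):=0$ for $\Re\la\le0$ and
\[
v_\eps(\la):=\Big(\log\frac{|U(\la)|}{C_1|1+\la|}-2\eps\Re\la\Big)_+, \qquad \Re\la\ge0.
\]
This function is continuous and subharmonic in $\C$. Suppose that $v_\eps\equiv0$ for all $\eps>0$. Then $U$ is a polynomial. By variation of constants, $u$ is an entire function of order at most $1/2$ with values in $L^2(J)$ for every bounded interval $J$. It is bounded for $\Re\la\le0$ and tends to zero as $\la\to-\infty$, so $u=0$ by the Phragm\'en--Lindel\"of principle. This contradicts $f\ne0$. Hence $v_\eps\not\equiv0$ for all small $\eps$.

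On each circle $|\la|=r$, the arcs where $v_\eps>0$ have angle at most $\pi$. If $r\in\cE_\eps$ is large, then $v_\eps(r)=0$ by \eqref{U.delta}, so they have angle at most $\pi/2$. Theorem~\ref{thm:Tsuji} gives
\[
\log r+\int_{\cE_\eps\cap[1,r]}\frac{\dd\la}\la\le\log\max_{|\la|\le2r}v_\eps(\la)+\BigO(1)\le p\log r+\BigO(1).\qedhere
\]
\end{proof}

\begin{lemma}[Distinct potentials]\label{lem:distinct}
Let $V_1\ne V_2$ satisfy Assumption~{\rm\ref{asm:sign}} and agree on $(-\infty,x_1)$. Let $\delta_1$, $\delta_2$ be the corresponding functions $\delta$ and let $\eps>0$. Then $\delta_1(\la)+\delta_2(\la)\ge2\e^{-\eps\la}$ for all $\la\ge1$ outside a set of finite measure $\dd\la/\la$.
\end{lemma}

\begin{proof}
The function $h(\la):=\Psi_{1,+}(x_1,\la)\wedge\Psi_{2,+}(x_1,\la)$ is holomorphic near $\Im\la\le0$, and $h\not\equiv0$ by Theorem~\ref{thm:BM}. By \eqref{Psi.bd}, $h(\la)\exp(-C(\ii\la)^{1/2})$ is bounded in the lower half plane for large $C$. Therefore $\int_1^\infty\la^{-2}\log^-|h|\,\dd\la<\infty$, and the set where $|h(\la)|<\e^{-\eps\la/2}$ has finite measure $\dd\la/\la$.

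The vectors $e_-$ of the two potentials are parallel. The triangle inequality for the chordal distance and \eqref{Psi.bd} give
\[
\delta_1(\la)+\delta_2(\la)\ge|e_{1,+}\wedge e_{2,+}|\ge|h(\la)|\e^{-C\sqrt\la},
\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:unique}}]
Replacing $V_j(x)$ by $\overline{V_j(-x)}$ if necessary, we can assume that $V_1=V_2$ on $(-\infty,x_1)$. We can also assume $p\ge1$. If $V_1\ne V_2$, then by Lemma~\ref{lem:distinct} the two sets $\cE_\eps$ cover $[1,\infty)$ up to a set of finite measure $\dd\la/\la$. Proposition~\ref{prop:angle} then gives $1\le2(p-1)$, contrary to $p<3/2$.
\end{proof}

\subsection{Construction of the potential}\label{ssec:RH}

Let $\eps>0$ be small and set
\[
\gamma:=\frac1{1-\eps}, \qquad \rho:=\frac32-\eps=\frac12+\frac1\gamma, \qquad \la_n:=n^\frac1\rho, \qquad b(t):=\frac{\rho}{2\eps}\,t^{-\eps}.
\]
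In this and the next section, $c$, $C$ and the constants in $\BigO(\cdot)$ and $\approx$ are \emph{independent of $\eps$}, while $C_\eps$ may depend on it. We use a parameter
\[
q\in Q:=\{q\in\C:|q|>1,\ |\arg q|<5\pi/9\},
\]
which will be close to $-V(x)$, and the abbreviations
\[
z:=(\la+q)^\frac12, \qquad \mu_n:=(\la_n+q)^\frac12, \qquad m:=|q|+|\la+q|.
\]
Notice that $b(m)m^{3/2}\approx m^\rho/\eps$. We define
\begin{equation}
\begin{gathered}
D(\la):=\prod_{n\ge1}\Big(1-\frac\la{\la_n}\Big)\e^{\la/\la_n}, \qquad Y(q):=\sum_{n\ge1}\big(\la_n^{-\frac12}-\mu_n^{-1}\big),\\
G(q,\la):=\sum_{n\ge1}\Big(\log\frac{\mu_n+z}{\sqrt{\la_n}}-\frac z{\mu_n}+\frac\la{2\la_n}\Big), \qquad \la+q\notin(-\infty,0].
\end{gathered}
\end{equation}

\begin{lemma}[Phase function]\label{lem:G}
The function $G$ is holomorphic and $\partial_qG=zY'(q)$. Its boundary values on $\la+q<0$ satisfy $\e^{G_++G_-}=D$. Moreover, the following hold.
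\begin{enumerate}[\upshape (i)]
\item $G=\frac23b(m)z^3+\BigO(m^\rho)$ and $Y'(q)=b(|q|)(1+\BigO(\eps))$.
\item $\log|D(\la)|\le C|\la|^\rho$ in $\C$, and $\log|D(\la)|\ge-C|\la|^\rho$ if $|\arg\la|\ge\pi/4$.
\item In the disc $|\la+q|<3|q|/4$ we have $\e^G=D^\frac12\exp(\frac23hz^3)$, where $D^\frac12$ is a holomorphic square root of $D$ and $h=b(|q|)(1+\BigO(\eps))$ is holomorphic in $(q,\la)$.
\item $Y(q)=\kappa q^{1-\eps}+\BigO(1)$ with some $\kappa=\kappa(\eps)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The counting function of $\{\la_n\}$ is $\lfloor t^\rho\rfloor$. Hence, for $t\ge1$,
\begin{equation}\label{sums}
\sum_{\la_n\le4t}\frac t{\la_n}+\sum_{\la_n>4t}\frac{t^2}{\la_n^2}=\BigO(t^\rho), \qquad \frac12\sum_{\la_n>4t}\la_n^{-\frac32}=b(t)+\BigO(t^{-\eps}).
\end{equation}
The first relation gives (ii). Since $|\arg\mu_n|<5\pi/18$ and $\Re z\ge0$, we have $|\mu_n+z|\approx|\mu_n|+|z|$. Also $|\mu_n|^2\approx\la_n+|q|$ and $|\la|\le m$. Thus the $n$-th term of $G$ is $\BigO(m/\la_n)$ if $\la_n\le4m$. If $\la_n>4m$, it equals
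\[
\frac12\log\Big(1+\frac q{\la_n}\Big)+\log\Big(1+\frac z{\mu_n}\Big)-\frac z{\mu_n}+\frac\la{2\la_n}=\frac{z^3}{3\la_n^{3/2}}+\BigO\Big(\frac{m^2}{\la_n^2}\Big).
\]
This proves the convergence and the first part of (i). The second part follows from $Y'=\frac12\sum\mu_n^{-3}$ by splitting the sum at $\la_n=4|q|$. The $q$-derivative of the $n$-th term of $G$ is $z/(2\mu_n^3)$, and $z$ changes sign across the cut. Together with $(\mu_n+z)(\mu_n-z)=\la_n-\la$, this gives the two identities.

In the disc in (iii) we have $|z/\mu_n|^2<4/5$, as $|\mu_n|^2\ge|q|\sin(4\pi/9)$. The even part of $G$ in $z$ is a branch of $\frac12\log D$. The odd part is
\[
\sum_{n\ge1}\Big(\operatorname{artanh}\frac z{\mu_n}-\frac z{\mu_n}\Big)=\frac23z^3\Big(Y'(q)+\BigO\Big(|q|\sum_{n\ge1}|\mu_n|^{-5}\Big)\Big),
\]
and the error in the bracket is $\BigO(|q|^{-\eps})$. This proves (iii). Finally, replacing $\lfloor t^\rho\rfloor$ by $t^\rho$ in $Y(q)=\int_0^\infty(t^{-1/2}-(t+q)^{-1/2})\,\dd\lfloor t^\rho\rfloor$ causes an error $\BigO(1)$, as one sees by integrating by parts. Now (iv) follows by scaling.
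\end{proof}

We write $\partial_y:=Y'(q)^{-1}\partial_q$ and $\Sigma_{\pm1}:=\{\la:0\le\pm\arg(\la+q)\le2\pi/3\}$.

\begin{proposition}[Solutions with Stokes multiplier $D$]\label{prop:RH}
For all sufficiently small $\eps$, there are holomorphic functions $W$ on $Q$ and $\psi_0,\psi_1,\psi_{-1}$ on $Q\times\C$ such that
\begin{equation}\label{Stokes}
\partial_y^2\psi_j=(\la+q+W)\psi_j, \qquad \psi_1-\psi_{-1}=D\psi_0.
\end{equation}
We have $W(q)=\BigO(1)$ if $\dist(q,\partial Q)\ge|q|/20$. For $\la\in\Sigma_{\pm1}$,
\begin{equation}\label{psi.bd}
\begin{aligned}
&|\psi_0\e^G|+|\psi_{\pm1}\e^{-G}|\le C_\eps,\\
&|\psi_0\e^G|\approx|\psi_{\pm1}\e^{-G}|\approx|z|^{-\frac12} \quad\text{if } |\la+q|\ge|q|/2.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{app:RH}.

(a) \emph{The Riemann--Hilbert problem.} Translate the four rays of the Airy problem so that they meet at $\la=-q$. We look for a matrix function $\Psi(\la)$, holomorphic off these rays and bounded near $-q$, whose jumps for $\arg(\la+q)=0$, $\pm2\pi/3$ and $\pi$ are, respectively,
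\begin{equation}\label{jumps}
\begin{pmatrix}1&D\\0&1\end{pmatrix}, \qquad \begin{pmatrix}1&0\\D^{-1}&1\end{pmatrix}, \qquad \begin{pmatrix}0&D\\-D^{-1}&0\end{pmatrix},
\end{equation}
and which satisfies
\[
\Psi=(I+\BigO(\la^{-1}))P_\infty, \quad \la\to\infty, \qquad P_\infty:=z^{-\sigma_3/2}S\e^{-G\sigma_3}.
\]
Here and in (c), expansions at $\la=\infty$ are only required to be locally uniform in $q$. The sector $|\arg(\la+q)|\ge2\pi/3$ lies in $|\arg\la|\ge4\pi/9$, so $D$ has no zeros there and both bounds in Lemma~\ref{lem:G}~(ii) apply. The jumps have determinant one, so there is at most one solution.

(b) \emph{Solvability.} By Lemma~\ref{lem:G}, $P_\infty$ has the third jump in \eqref{jumps}. In the disc $\cU:=\{|\la+q|<|q|/2\}$, set
\[
P_0:=h^{\sigma_3/6}A(\zeta)D^{-\sigma_3/2}, \qquad \zeta:=h^\frac23(\la+q).
\]
In each of the four sectors of $\cU$ we use here the entire continuation of $A$ from the corresponding sector. Then $P_0$ has exactly the jumps \eqref{jumps}. Let $N:=b(|q|)|q|^{3/2}\ge c/\eps$. Since $\arg h=\BigO(\eps)$, the expansion \eqref{Airy} applies and gives
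\[
P_0=z^{-\sigma_3/2}S(I+\BigO(N^{-1}))\e^{-G\sigma_3} \qquad\text{on }\partial\cU.
\]
We write $\Psi=RP_0$ in $\cU$ and $\Psi=RP_\infty$ outside. Then $R$ has jumps only on $\partial\cU$ and on the first three rays outside $\cU$. On these rays, the jump is the conjugate by $z^{-\sigma_3/2}S$ of a unipotent triangular matrix with entry $D\e^{-2G}$ or $D^{-1}\e^{2G}$. There $z^3=|z|^3$ or $z^3=-|z|^3$, respectively, and $|z|^2\ge m/3$. By Lemma~\ref{lem:G}, the entry is $\BigO(\exp(-cb(m)m^{3/2}))$ for small $\eps$.

In the variable $\xi:=(\la+q)/|q|$, the function $\widetilde R:=|q|^{\sigma_3/4}R|q|^{-\sigma_3/4}$ thus has jumps $I+\BigO(N^{-1}\e^{-|\xi|})$ on a fixed contour. The jumps are analytic, and the same bounds hold near the circle and in small sectors around the rays. For small $\eps$, the small norm theorem provides a solution with $\det R=1$ and
\begin{equation}\label{R.bd}
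\widetilde R=I+\BigO\big(N^{-1}(1+|\xi|)^{-1}\big).
\end{equation}
Moreover,
\begin{equation}\label{R.exp}
R=I+\frac1\la\begin{pmatrix}\alpha&\beta\\ *&-\alpha\end{pmatrix}+\BigO(\la^{-2}), \qquad \alpha=\BigO\Big(\frac{|q|}N\Big), \quad \beta=\BigO\Big(\frac{|q|^\frac12}N\Big).
\end{equation}

(c) \emph{The differential equation.} The cyclic product of the jumps around $-q$ is the identity, and $D^{-1}$ occurs only in the sector where it is holomorphic. Hence the restrictions of $\Psi$ to $\Sigma_1$ and $\Sigma_{-1}$ extend to entire functions of $\la$. We denote their first rows by $(\psi_0,\psi_1)$ and $(\psi_0,\psi_{-1})$. The first jump in \eqref{jumps} shows that this is consistent and gives the second identity in \eqref{Stokes}.

For $q$ near a given $q_0$, one can keep the disc and the three outer rays of $q_0$ in step (b). By analyticity of the jumps and uniqueness, this leads to the same entire functions. The jumps of $R$ then depend holomorphically on $q$, and so do $R$, $\alpha$, $\beta$ and $\psi_j$.

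The matrices \eqref{jumps} are independent of $q$, so $L:=(\partial_y\Psi)\Psi^{-1}$ is entire in $\la$. From $\partial_yG=z$ we get
\[
(\partial_yP_\infty)P_\infty^{-1}=\begin{pmatrix}0&\ii\\-\ii(\la+q)&0\end{pmatrix}+\BigO(\la^{-1}).
\]
By \eqref{R.exp} and Liouville's theorem,
\[
L=\begin{pmatrix}-\ii\beta&\ii\\-\ii(\la+q-2\alpha)&\ii\beta\end{pmatrix}.
\]
The first row of $\partial_y^2\Psi=(\partial_yL+L^2)\Psi$ is the equation in \eqref{Stokes} with
\[
W:=-2\alpha-\beta^2-\ii\partial_y\beta.
\]
By \eqref{R.exp} and Cauchy's estimate, $W=\BigO(|q|/N)=\BigO(1)$ on the stated set.

(d) \emph{Bounds.} By \eqref{R.bd}, $R_{11}=1+\BigO(N^{-1})$ and $R_{12}=\BigO(N^{-1}m^{-1/2})$. Inserting this into $\Psi=RP_\infty$ gives \eqref{psi.bd} outside $\cU$. In $\cU$, the two rows of $A(\zeta)\exp(\frac23\zeta^{3/2}\sigma_3)$ are $\BigO(1)$ and $\BigO(N^{1/6})$. Hence the first row of $\Psi\e^{G\sigma_3}$ is $\BigO(|h|^{1/6}+1)$, which is at most $C_\eps$.
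\end{proof}

\subsection{Incompleteness}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:incomplete}}]
We show that the claim holds for $\gamma=1/(1-\eps)$ and all sufficiently small $\eps$.

(a) \emph{The potential.} Let $q(x)$ solve $q'=-\ii/Y'(q)$ with $q(0)=2$. By Lemma~\ref{lem:G}~(i), $\arg q'=-\pi/2+\BigO(\eps)$ and $|q'|\le C|q|^\eps$. Thus $q$ exists on $\R$ and stays in a double cone of opening $\BigO(\eps)$ around the line $2+\ii\R$, with vertex $2$. In particular, $\dist(q,\partial Q)\ge|q|/10$. Since $Y(q(x))=Y(2)-\ii x$, Lemma~\ref{lem:G}~(iv) gives $q(x)=(-\ii x/\kappa)^\gamma(1+o(1))$ as $|x|\to\infty$. We define
\[
V(x):=-q(x)-W(q(x)).
\]
This function is real analytic, and $|V'|\le C|q'|\le C_\eps\langle x\rangle^{\gamma-1}$ by Cauchy's estimate. It satisfies \eqref{V.asym} up to the factor $\kappa^{-\gamma}$. In particular, $\Re V$ and $-\Re q$ tend to $+\infty$. Adding a constant and rescaling $x$, one arrives at the normalisation in the theorem. These operations do not affect the remaining claims, so we continue with $V$ as defined.

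As $\partial_x=-\ii\partial_y$, the functions $\psi_j(x,\la):=\psi_j(q(x),\la)$ solve $-\psi''+V\psi=\la\psi$. For fixed $\la$ and $x\to\pm\infty$, we have $\arg(\la+q)\to\mp\pi\gamma/2$. Thus $\la\in\Sigma_{\mp1}$ and $\Re G\le-|q|^\rho$ for large $|x|$. By \eqref{psi.bd}, $\psi_{\mp1}$ is non-zero and square integrable at $\pm\infty$, while $\psi_0$ is square integrable at neither end. By \eqref{Stokes}, $\la$ is an eigenvalue if and only if $D(\la)=0$. The resolvent is compact, so $\sigma(T)=\{\la_n\}$.

(b) \emph{An entire multiplier.} Set
\[
\varphi_0:=D\psi_0, \qquad \varphi_1:=-\psi_1, \qquad \varphi_{-1}:=\psi_{-1},
\]
so that
\begin{equation}\label{sum.zero}
\varphi_0+\varphi_1+\varphi_{-1}=0.
\end{equation}
For $j\in\{0,\pm1\}$, let $\Pi_j$ be the sector $|\arg(\la+q)-j\pi/2|\le\pi/12$. By \eqref{psi.bd} and Lemma~\ref{lem:G},
\begin{equation}\label{phi.bd}
|\varphi_j|\le C_\eps\exp\big(-\tfrac14b(m)|z|^3+C_2m^\rho\big), \qquad \la\in\Pi_j,
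\end{equation}
with an absolute constant $C_2$. Fix an integer $k\ge4(C_2+1)$ and let
\[
F(\la):=\prod_{n\ge1}\Big(1+\frac{\la^2}{\la_n^2}\Big)^k.
\]
This is an even entire function of order $\rho$ with indicator $k\pi\cos(\rho\vartheta)/\sin(\pi\rho/2)$ for $|\vartheta|\le\pi/2$, see \cite[Lect.~12]{Levin}. For small $\eps$, it follows that
\[
|F(\la)|\le C_\eps\e^{5k|\la|^\rho} \quad\text{in }\C, \qquad |F(\la)|\le C_\eps\e^{-\frac k2|\la|^\rho} \quad\text{if }\Big||\arg\la|-\frac\pi2\Big|\le\frac\pi9.
\]
We claim that, for small $\eps$,
\begin{equation}\label{F.phi}
|F(\la)\varphi_j(x,\la)|\le C_\eps\e^{-m^\rho}, \qquad x\in\R, \quad \la\in\Pi_j.
\end{equation}
If $|\la+q|\ge|q|/10$, then $|z|^2\ge m/11$. The exponent obtained from \eqref{phi.bd} and the first bound on $F$ is at most $(5k+C_2-c/\eps)m^\rho\le-m^\rho$. If $|\la+q|\le|q|/10$, it suffices to consider large $|x|$. Then the second bound on $F$ applies and $|\la|^\rho\ge m^\rho/2$, so the exponent is at most $(C_2-k/4)m^\rho\le-m^\rho$. This proves \eqref{F.phi}.

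(c) \emph{Elements of $\cN(T)$.} For $a\in\C$, let $\Gamma_j(a):=a+\ii^j[0,\infty)$, oriented away from $a$. Given a polynomial $P$ and $\mu\in\C$, define
\begin{align*}
f(x)&:=\sum_{j=-1}^1\int_{\Gamma_j(a)}P(\la)F(\la)\varphi_j(x,\la)\,\dd\la,\\
u(x,\mu)&:=\sum_{j=-1}^1\int_{\Gamma_j(a)}\frac{P(\la)F(\la)\varphi_j(x,\la)}{\la-\mu}\,\dd\la, \qquad \Re a>\Re\mu.
\end{align*}
The integrals converge locally uniformly by \eqref{F.phi}. If $a$ is replaced by another admissible point $a'$, then by Cauchy's theorem each integral changes by the integral over the segment between $a$ and $a'$. These changes cancel by \eqref{sum.zero}. Hence $f$ and $u$ are independent of $a$, the function $u(x,\cdot)$ is entire, and
\[
-u''+(V-\mu)u=f.
\]
We now select $a=-q(x)$. For $\mu$ in a bounded set, $\Re a\ge\Re\mu+1$ once $|x|$ is large. By \eqref{F.phi}, both $|f(x)|$ and $|u(x,\mu)|$ are bounded by a multiple of $\exp(-\frac12|q(x)|^\rho)$, locally uniformly in $\mu$. Thus $u$ is entire with values in $L^2(\R)$. Moreover, $u'\in L^2(\R)$ by \eqref{Cacc} with expanding cut-offs, so $u(\cdot,\mu)\in\Dom(T)$. We conclude that $f\in\cN(T)$ and $u=u_f$.

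(d) \emph{Injectivity.} Let $P\ne0$ and $\arg\mu=\pi/6$. Moving the vertex from a real $a>\Re\mu$ to $0$, the ray $\Gamma_1$ crosses the pole. Hence
\[
u(0,\mu)=2\pi\ii\,P(\mu)F(\mu)\varphi_1(0,\mu)+\sum_{j=-1}^1\int_{\Gamma_j(0)}\frac{P(\la)F(\la)\varphi_j(0,\la)}{\la-\mu}\,\dd\la.
\]
As $|\mu|\to\infty$, the sum tends to zero. On the other hand, $|F(\mu)|\ge1$, and $|\varphi_1(0,\mu)|\to\infty$ by \eqref{psi.bd} and Lemma~\ref{lem:G}~(i). Thus $u_f\not\equiv0$ and $f\ne0$. The linear map $P\mapsto f$ is therefore injective, and $\dim\cN(T)=\infty$.
\end{proof}

\section{Applications and examples}\label{sec:appl}

By Proposition~\ref{prop:angle}, the eigensystem is complete if Assumption~\ref{asm:sign} holds, the resolvent lies in $\cS_p$ with $p<2$ and, for every $\eps>0$,
\begin{equation}\label{criterion}
\int_{[1,\infty)\setminus\cE_\eps}\frac{\dd\la}\la<\infty.
\end{equation}
This allows one to check that a given potential is not exceptional.

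\subsection{Power potentials}

\begin{proposition}\label{prop:power}
Let $V(x)=\e^{\ii\vartheta\sgn x}|x|^\gamma$ on $\R$, where $2/3<\gamma\le2$, $0<\vartheta\le\pi/2$ and $\vartheta\ne\pi\gamma/2$. Then the eigensystem of $T$ is complete.
\end{proposition}

\begin{proof}
The Schatten class condition holds by Theorem~\ref{thm:GS}. Let $M$ be the Weyl function of $-\partial_x^2+x^\gamma$ on $(0,\infty)$. Its representation in \cite{GeSi} as a Laplace transform, with amplitude $t^\gamma+\BigO(t^{2\gamma+2})$ as $t\to0$, gives
\[
M(-k^2)=-k-\Gamma(1+\gamma)(2k)^{-1-\gamma}(1+o(1))
\]
as $k\to\infty$ along rays in $\Re k>0$. Let $\omega:=\e^{\ii\vartheta/(2+\gamma)}$. Scaling and analytic continuation in the coupling constant show that $M_+(\la):=\psi_+'(0,\la)/\psi_+(0,\la)$ equals $\omega M(\omega^{-2}\la)$. With $k=\ii\omega^{-1}\sqrt\la$ and $\la\to+\infty$, we obtain
\[
\Re M_+(\la)=-\Gamma(1+\gamma)(2\sqrt\la)^{-1-\gamma}\big(\sin(\vartheta-\pi\gamma/2)+o(1)\big).
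\]
For real $\la$, the solution $\psi_-(x)$ is a multiple of $\overline{\psi_+(-x)}$. With $x_1=0$ and large $\la$, this gives
\[
\delta(\la)=\frac{2|\Re M_+(\la)|}{1+|M_+(\la)|^2}\gs\la^{-\frac{3+\gamma}2},
\]
so \eqref{criterion} holds.
\end{proof}

In particular, for $\gamma>2/3$ the eigensystem of $-\partial_x^2+\ii\sgn(x)|x|^\gamma$ is complete if and only if $\gamma\ne1$. Proposition~\ref{prop:power} also covers, up to reflection, the operators $-\partial_x^2-(\ii x)^\gamma$ of Bender and Boettcher \cite{BB} with $1<\gamma<2$. Their potentials are the leading terms in \eqref{V.asym}. Hence completeness is not determined by the leading asymptotics of the potential.

\subsection{Perturbations of the complex Airy operator}

\begin{proposition}
Let $0\ne V_0\in L^\infty(\R)$ have compact support. Then the eigensystem of $-\partial_x^2+\ii x+V_0$ is complete in $L^2(\R)$.
\end{proposition}

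\begin{proof}
Let $V_1:=\ii x+\|V_0\|_{L^\infty}$ and $V_2:=V_1+V_0$, and take $x_1$ to the left of the support of $V_0$. Up to a shift of $\la$, the Weyl solutions for $V_1$ are multiples of $\operatorname{Ai}(\e^{\pm2\pi\ii/3}(\la-\ii x))$. The Wronskian of these two functions is constant, while at $x_1$ both have modulus $\exp((\frac23+o(1))\la^{3/2})$ as $\la\to+\infty$. Thus $\delta_1(\la)\ls\exp(-\la^{3/2})$, and Lemma~\ref{lem:distinct} gives \eqref{criterion} for $V_2$. The resolvent lies in $\cS_p$ for all $p>3/2$ by Theorem~\ref{thm:GS}.
\end{proof}

\appendix

\section{Used known results}\label{app}

\subsection{Schr\"odinger operators with accretive potentials}

\begin{theorem}[{\cite{BK,Kato}, see also \cite[Sec.~VII.2]{EE}}]\label{thm:BK}
Let $V\in L^1_\loc(\Omega)$ with $\Re V\ge0$. The operator $-\Delta+V$ on
\[
\{u\in H^1_0(\Omega)\,:\,Vu\in L^1_\loc(\Omega),\ -\Delta u+Vu\in L^2(\Omega)\}
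\]
has an m-accretive closure $T$, and it is already closed if $d=1$. The adjoint $T^*$ corresponds to $\overline V$. Moreover, $\Re\langle Tu,u\rangle\ge\|\nabla u\|^2$ and $|\e^{-tT}f|\le\e^{t\Delta}|f|$, where $\e^{t\Delta}$ is the heat semigroup of $\R^d$.
\end{theorem}

We say that $V$ \emph{admits a multiplier} if there is a weakly differentiable $\Phi:\Omega\to[-1,1]$ with two properties. First, $|\nabla\Phi|\le\eps|V|^{1/2}+C_\eps$ for every $\eps>0$. Second, $|\Im V|-\Phi\Im V$ is form bounded on $C_0^\infty(\Omega)$ with respect to $-\Delta+|V|$ with relative bound zero. Assumption~\ref{asm:sign} is sufficient for this, see \cite[Ex.~2.5]{GS}.

\begin{theorem}[{\cite[Thm.~2.2, Cor.~2.10]{GS}, cf.~\cite{AH}}]\label{thm:GS}
Let $V\in L^1_\loc(\Omega)$ be accretive and admit a multiplier. Then $\||V|^\frac12u\|\ls\|Tu\|+\|u\|$ on $\Dom(T)$. If moreover $\Omega=\R^d$, $V\in L^2_\loc(\R^d)$ and \eqref{growth} holds with $\gamma>0$, then $(T+1)^{-1}\in\cS_p$ for all $p>d(\gamma+2)/(2\gamma)$.
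\end{theorem}

\begin{theorem}[Borg--Marchenko theorem, \cite{BPW}]\label{thm:BM}
An accretive potential in $L^1_\loc([x_1,\infty))$ is uniquely determined by its Weyl function $\psi_+'(x_1,\la)/\psi_+(x_1,\la)$, $\Re\la<0$, where $\psi_+$ is the square integrable solution.
\end{theorem}

\subsection{Inequalities of Carleman}

\begin{theorem}[{\cite[Sec.~XI.6, XI.9]{DS}}]\label{thm:Carleman}
If $K\in\cS_2$ and $1-K$ is invertible, then
\[
|{\det}_2(1-K)|\le\e^{\frac12\|K\|_{\cS_2}^2}, \qquad \|{\det}_2(1-K)(1-K)^{-1}\|\le\e^{\frac12(1+\|K\|_{\cS_2}^2)}.
\]
For $K\in\cS_p$ with $p\ge1$, the analogous quantities with the regularised determinant of order $\lceil p\rceil$ are bounded by $\exp(C_p(1+\|K\|_{\cS_p}^p))$.
\end{theorem}

\begin{theorem}[{\cite[Sec.~8.1]{Hayman}}]\label{thm:Tsuji}
Let $v\ge0$ be continuous, subharmonic and non-constant in $\C$. Let $\theta:[1,\infty)\to[\pi/2,\pi]$ be measurable and suppose that every arc of $\{|\la|=t,\ v(\la)>0\}$ has angle at most $\theta(t)$. Then
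\[
\log\max_{|\la|\le2r}v(\la)\ge\pi\int_1^r\frac{\dd t}{t\theta(t)}-\BigO(1), \qquad r\to\infty.
\]
\end{theorem}

\subsection{Riemann--Hilbert problems}\label{app:RH}

The following two facts can be found in \cite[Chap.~7]{Deift} and \cite[Sec.~7]{DKMVZ}.

\emph{The Airy problem.} Orient the rays $\arg\zeta=0$, $\pm2\pi/3$ and $\pi$ from left to right. There is a matrix function $A$ with $\det A=1$, holomorphic off these rays, whose boundary values satisfy $A_+=A_-J$ with $J$ as in \eqref{jumps} for $D=1$, and
\begin{equation}\label{Airy}
A(\zeta)=\zeta^{-\sigma_3/4}S\big(I+\BigO(\zeta^{-\frac32})\big)\e^{-\frac23\zeta^{3/2}\sigma_3}, \quad \zeta\to\infty, \qquad S:=\frac1{\sqrt2}\begin{pmatrix}1&\ii\\\ii&1\end{pmatrix}.
\end{equation}
In each of the four sectors, $A$ is the restriction of an entire function built from Airy functions. For this function, \eqref{Airy} remains valid in a slightly larger sector, with the powers continued analytically.

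\emph{The small norm theorem.} Consider a fixed contour consisting of finitely many arcs and rays. Suppose that the jump matrices have determinant one and that their cyclic product at each intersection point is the identity. Suppose further that they are analytic and equal to $I+\BigO(\epsilon\,\e^{-|\xi|})$ in fixed neighbourhoods of the arcs and in fixed sectors around the rays. For small $\epsilon$, the Riemann--Hilbert problem normalised by $R(\infty)=I$ then has a unique solution, given by a Neumann series. It satisfies $\det R=1$, $R=I+\BigO(\epsilon/(1+|\xi|))$ and $R=I+R_1/\xi+\BigO(\xi^{-2})$, uniformly up to the contour. It depends holomorphically on a parameter if the jumps do.

\end{document}
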